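\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\G{{\mathrm G}}
\newcommand\M{{\mathrm M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cL{{\mathcal L}}
\newcommand\cP{{\mathcal P}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\fg{{\mathfrak g}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fL{{\mathfrak L}}
\newcommand\fn{{\mathfrak n}}
\newcommand\ab{{\mathrm{ab}}}
\newcommand\sh{{\mathrm{sh}}}
\newcommand\lo{{\mathrm{lo}}}
\newcommand\ind{\operatorname{ind}}
\newcommand\codim{\operatorname{codim}}
\newcommand\covol{\operatorname{covol}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\LH{\mathrm{L}_H(x)}
\newcommand\Lnu{\mathrm{L}_H^{nu}(x)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
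\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{step}{Step}

\begin{document}

\title{Counting lattices over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a simply connected Chevalley group of rank at least $2$ over a local field of large characteristic $p$. Salehi Golsefidy asked whether the number of lattices of covolume at most $x$ in $H$ is $x^{(c+o(1))\log x}$ for some constant $c$. We prove that for the types $\mathrm G_2$, $\mathrm F_4$ and $\mathrm E_8$ this number is $x^{(1/8+o(1))\log_p x}$. For every other type the non-uniform lattices grow with a constant strictly larger than $1/8$, though by at most $O(1/\log p)$. The excess is produced by the center of $H$ and by curves with many points over finite fields. It disappears when such curves are excluded.
\end{abstract}

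\maketitle

\section{Introduction}

Let $H$ be a simple group of rank at least $2$ over a local field, with a fixed Haar measure. Denote by $\LH$ the number of lattices in $H$ of covolume at most $x$, counted up to automorphisms of $H$, and by $\Lnu$ the number of non-uniform ones. The basic problem is to find the asymptotic behavior of $\log\LH$.

For real groups it was conjectured in \cite{GLNP} that all lattices together grow like the subgroups of a single lattice, that is, like $x^{(\gamma(H)+o(1))\log x/\log\log x}$. Belolipetsky and Lubotzky \cite{BL1} disproved this by using class field towers to construct $x^{c\log x}$ lattices. They asked whether $\log\LH/(\log x)^2$ converges. In \cite{BL2} they showed that for most $H$ the conjecture does hold for the non-uniform lattices, whose fields of definition have bounded degree.

In positive characteristic the subgroups of a single lattice already grow like $x^{\log x}$, by the work of Lubotzky \cite{Lu} and Ab\'ert, Nikolov and Szegedy \cite{ANS}. Salehi Golsefidy \cite{SG} proved that $x^{c_1\log x}\le\LH\le x^{c_2\log x}$, the upper bound being subject to standard conjectures which are known in most cases. He also asked whether $\log\LH/(\log x)^2$ has a limit \cite[Question~5]{SG}. As far as we know, such a limit has not been shown to exist for any group of higher rank, in any characteristic.

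\medskip

From now on $F=\F_q(\!(t)\!)$ has characteristic $p$, and $H$ is the group of $F$-points of the simply connected Chevalley group with an irreducible root system $\Phi$ of rank at least $2$. Unless $\Phi$ is of type $\mathrm A$, every lattice in $H$ is non-uniform, so that $\LH=\Lnu$.

\begin{theorem}\label{thm1}
There are positive constants $p_0$, $c$ and $C$, depending only on $\Phi$, such that the following holds for $p\ge p_0$.
\begin{itemize}
\item[(i)] If $\Phi$ is of type $\mathrm G_2$, $\mathrm F_4$ or $\mathrm E_8$, then
$$\lim_{x\to\infty}\frac{\log_p\LH}{(\log_p x)^2}=\frac18 .$$
\item[(ii)] For every other type,
$$\liminf_{x\to\infty}\frac{\log_p\Lnu}{(\log_p x)^2}>\frac18$$
and
$$\frac18+\frac{c}{\log q}\le\limsup_{x\to\infty}\frac{\log_p\Lnu}{(\log_p x)^2}\le\frac18+\frac{C}{\log p}.$$
\end{itemize}
\end{theorem}

The types in (i) are exactly those with trivial center. The next result locates the excess in (ii). Let $\cK$ be a non-empty family of global function fields, each having a completion isomorphic to $F$. Call $\cK$ \emph{asymptotically bad} if, for every $y$, the number of places with residue field of order at most $y$ is $o(g)$ as the genus $g$ tends to infinity in $\cK$. A single field is an example, and so is a family of extensions of bounded degree of a rational function field. Let $\mathrm L^{nu}_{H,\cK}(x)$ count the non-uniform lattices whose field of definition lies in $\cK$.

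\begin{theorem}\label{thm2}
Let $\Phi$ be of any type and let $p\ge p_0$. For every asymptotically bad family $\cK$,
$$\lim_{x\to\infty}\frac{\log_p \mathrm L^{nu}_{H,\cK}(x)}{(\log_p x)^2}=\frac18 .$$
\end{theorem}

Thus one commensurability class accounts for the growth of all non-uniform lattices if and only if the center is trivial. The phenomenon found in \cite{BL1} does occur in positive characteristic, but it affects the constant and leaves the growth type unchanged. Theorem~\ref{thm2} is the counterpart of the main theorem of \cite{BL2}, and it needs no hypothesis on class groups.

We do not prove that the limit exists in case (ii), we do not compute $p_0$, and we do not treat the uniform lattices of type $\mathrm A$. The problems about real groups in \cite{BL1} and \cite{BL2} are not settled here.

\medskip

The lower bounds combine Shalev's count of subspaces \cite{Sh}, which is the source of the number $1/8$, with the idea of \cite{BL1} of letting the field run through a tower. They are proved in Sections~\ref{sec:lower} and~\ref{sec:center}.

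For the upper bounds, in Section~\ref{sec:upper}, we first reduce to counting subgroups in abelianizations of lattices. This reduction is in the spirit of the container method \cite{BMS,ST}; see \cite{RT} for a related reduction to nilpotent subgroups. We then compare the abelianization of a compact open subgroup with its volume. Graded Lie algebras were used for this purpose in \cite{LS,BG,ANS,SG,CKR}, and our use of sumsets follows Barnea and Guralnick \cite{BG}. As in \cite{LN}, finite quotients are controlled by the Larsen--Pink theorem.

The main difficulty is that a curve of genus $g$ may have a number of small places proportional to $g$. A bounded loss at each place, which is harmless for a fixed field, then changes the answer. The center causes exactly such a loss, and for part (i) we have to show that nothing else does.

\section{Notations and conventions}

The rank of $\Phi$ is $l$, its Coxeter number is $h$, and $D=l+\#\Phi$. We write $Z$ for the center of a simply connected group of type $\Phi$, and call $\Phi$ \emph{centerless} if $Z=1$. Let $\kappa$ be an algebraic closure of $\F_p$.

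The letter $C$ denotes constants which depend only on $\Phi$, and in particular not on $p$. Its value may change from line to line. We always assume that $p$ is large in terms of $\Phi$, and at least that $p>D$. The constants implied by $O(\cdot)$ and $o(\cdot)$ may depend on $F$. Logarithms without a subscript are to base $2$, and $n=\log_p x$.

The minimal number of generators of a finite group $A$ is $d(A)$. Commutator subgroups of profinite groups are understood to be closed, and $K^{\ab}=K/[K,K]$.

A global function field $k$ has genus $g$ and a constant field of order $q_k$. At a place $v$ it has completion $k_v$, ring of integers $\cO_v$, and a residue field of order $q_v=p^{f_v}$. For a finite set $S$ of places, $f(S)=\sum_{v\in S}f_v$.

\section{Group theoretic background}

We need three known results about finite groups.

\begin{thm}\label{thm:finite}
\
\begin{itemize}
\item[(a)] {\rm(\cite{BLe})} If $B\le Y$ and $[B:B\cap B^y]\le m$ for all $y\in Y$, then $Y$ has a normal subgroup $B_1$ such that the indices of $B\cap B_1$ in $B$ and in $B_1$ are bounded in terms of $m$.
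\item[(b)] {\rm(\cite[Proposition~1.2]{DS})} Let $Y\le X$, and suppose that a random element of $Y$ commutes with a random element of $X$ with probability at least $\delta$. Then there are $T\trianglelefteq X$ and $E\le Y$ such that $[X:T]$, $[Y:E]$ and $|[T,E]|$ are bounded in terms of $\delta$.
\item[(c)] {\rm(\cite[Theorem~0.2]{LP})} Let $L\le\mathrm{GL}_D(\F_q)$ have no non-trivial normal $p$-subgroup. Then $L$ has normal subgroups $L_2\le L_1$ such that $[L:L_1]$ is bounded in terms of $D$, $L_1/L_2$ is a direct product of non-abelian simple groups, and $L_2$ is abelian of order prime to $p$.
\end{itemize}
\end{thm}

\begin{prop}\label{prop:sections}
For every $\epsilon>0$ there is $c_\epsilon$ with the following property. If $|\cG|\le 2^N$ and $N\ge1$, then the number of subgroups of index at most $m$ in $\cG$ is at most
$$2^{\epsilon N^2+c_\epsilon N}\max_{A\le\cG}\#\{K \mid [A,A]\le K\le A,\ [\cG:K]\le c_\epsilon m\}.$$
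\end{prop}

\begin{proof}
Fix an integer $s\ge 2/\epsilon$. In this proof all bounds depend only on $s$. Call two subgroups \emph{close} if their intersection has bounded index in both. Every section of $\cG$ is generated by $N$ elements, so only $2^{O(N)}$ subgroups are close to a given one. It is therefore enough to attach to each $Y\le\cG$ a group $A$, taken from a list of length $2^{2N^2/s+O(N)}$, such that $Y$ is close to a group between $[A,A]$ and $A$.

Choose $B_0\le Y$ maximizing $\log|B_0|-s\,d(B_0)$. Then $d(B_0)\le N/s$, and adjoining $j$ elements of $Y$ to $B_0$ multiplies its order by at most $2^{sj}$. In particular $[B_0:B_0\cap B_0^y]\le 2^s$ for $y\in Y$. By Theorem~\ref{thm:finite}(a), $B_0$ is close to some $B_1\trianglelefteq Y$. Any $j$ elements of $\bar Y=Y/B_1$ generate a group of order at most $c_12^{sj}$, where $c_1$ is bounded.

We claim that the commuting probability of $\bar Y$ is bounded below. Let $y_1,y_2,\dots$ be independent uniform elements of $\bar Y$, and let $X_j=\langle y_1,\dots,y_j\rangle$. Fix a bounded integer $J>\max(2^{6s},\log c_1)$. Since $\log|X_{2J}|\le 3sJ$, there is $j\in[J,2J)$ for which the expectation of $\log[X_{j+1}:X_j]$ is at most $3s$. Put $y=y_{j+1}$. With probability at least $1/2$ we have $[X_{j+1}:X_j]\le2^{6s}<j$. In that event two of $y_1,\dots,y_j$ lie in the same left coset of $X_j\cap yX_jy^{-1}$.

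Hence for some fixed $i<i'\le j$, the element $z=y_i^{-1}y_{i'}$ satisfies $y^{-1}zy\in X_j$ with probability at least $j^{-2}$. Given $y_1,\dots,y_j$, this event has probability at most $c_12^{sj}/|z^{\bar Y}|$. As $z$ is uniformly distributed, the expectation of $1/|z^{\bar Y}|$ is the commuting probability, and the claim follows.

Apply Theorem~\ref{thm:finite}(b) to the pair $\bar Y\le\bar Y$, and let $Y_1$ be the preimage in $Y$ of the intersection of the two resulting subgroups. Then $Y_1$ is close to $Y$, and $B_2=[Y_1,Y_1]B_1$ is close to $B_0$. So there are at most $2^{N^2/s+O(N)}$ possibilities for $B_2$.

Start with $X=N_\cG(B_2)/B_2$, which contains the abelian group $\bar Y_1=Y_1/B_2$. As long as some element of $\bar Y_1$ has more than $2^s$ conjugates in $X$, replace $X$ by its centralizer. This stops after at most $N/s$ steps, so there are at most $2^{N^2/s}$ possibilities for the final $X$.

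Now Theorem~\ref{thm:finite}(b) applies to $\bar Y_1\le X$ and gives $T$ and $E$. The group $R=[T,E]$ is normal in $T$, and there are $2^{O(N)}$ possibilities for the pair $(T,R)$. Let $A\le\cG$ be the preimage of the center of $T/R$. The preimage of $(E\cap T)R$ lies between $[A,A]$ and $A$, and it is close to $Y$.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $M$ be a finite abelian group, and let $M_0$ be a subgroup of index at most $2^u$ with $d(M_0)\le b$ and $|M_0|\le p^b$. For real $j\ge0$, the number of subgroups of index at most $p^j$ in $M$ is at most
$$|M|^3\,2^{u(b+u)}\,p^{(b+j)^2/8}.$$
\end{lemma}

\begin{proof}
A subgroup $K$ is determined by $K_0=K\cap M_0$, by its image $\bar K$ in $M/M_0$, and by an element of a torsor under $\mathrm{Hom}(\bar K,M_0/K_0)$. The last two data allow at most $2^{u^2}\cdot 2^{ub}$ choices. So we may assume that $M=M_0$.

For a prime $\ell$ and $i\ge1$, let $\lambda_{\ell,i}\le b$ be the dimension of $\ell^{i-1}M/\ell^iM$. Write the corresponding number for a subgroup as $(1-\theta_{\ell,i})\lambda_{\ell,i}$. There are at most $|M|$ possible systems $(\theta_{\ell,i})$. By Birkhoff's formula \cite{Bu}, each of them occurs for at most
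$$\prod_{\lambda_{\ell,i}>0} 4\,\ell^{\,\theta_{\ell,i}(1-\theta_{\ell,i})\lambda_{\ell,i}^2}\le |M|^2\,p^{\,b\sum w_{\ell,i}\theta_{\ell,i}(1-\theta_{\ell,i})}$$
subgroups, where $w_{\ell,i}=\lambda_{\ell,i}\log_p\ell$. Here $\sum w_{\ell,i}=\log_p|M|\le b$, and $j'=\sum w_{\ell,i}\theta_{\ell,i}$ is $\log_p$ of the index, so $j'\le j$. By concavity the exponent of $p$ is at most $j'(b-j')$. Finally, $(b+j')^2-8j'(b-j')=(b-3j')^2\ge0$.
\end{proof}

\section{Loop algebras}\label{sec:loop}

Let $\fg=\ft\oplus\bigoplus_\alpha\kappa e_\alpha$ be the Lie algebra of the simply connected group of type $\Phi$ over $\kappa$, and let $T$ be the maximal torus with Lie algebra $\ft$. As $p>D$, the algebra $\fg$ is simple and its Killing form is non-degenerate.

Let $\theta$ be a pinned automorphism of order $e\in\{1,2,3\}$. Extend it to $\fg[u,u^{-1}]$ by multiplying $u$ by a primitive $e$-th root of unity. The fixed subalgebra $\cL$ is free of rank $D$ over $\kappa[t,t^{-1}]$, where $t=u^e$. Put $T_\theta=(T^\theta)^\circ$. A point $\xi\in X_*(T_\theta)\otimes\R$ defines a grading $\cL=\bigoplus_{r\in\R}\cL_r$, in which $e_\alpha u^i$ has degree $\alpha(\xi)+i/e$ and $\ft u^i$ has degree $i/e$. In each $\cL_r$ the non-zero weights of $T_\theta$ have multiplicity one.

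For a graded subspace $U$ of finite codimension in $\cL_{\ge0}$ put
$$\ind U=\tfrac12(D-\dim\cL_0)+\dim\cL_{\ge0}/U .$$
The $\kappa[t]$-dual of $\cL_{\ge0}$ with respect to the Killing form is $\cL_{>-1}$. So if $U$ is a $\kappa[t]$-module with dual $U^*$, then $\ind U=\frac12\dim U^*/U$. This has two consequences. For $e=1$, $\ind U$ is the relative codimension of $U$ with respect to $\fg[u]$. For any $e$, extension of scalars from $\kappa[t]$ to $\kappa[u]$ multiplies the index of a module by $e$.

\begin{prop}\label{prop:loop}
Let $U$ and $B$ be graded subspaces of finite codimension in $\cL_{\ge0}$ with $[U,U]\subseteq B$. Then $\ind B\le2\ind U$. Moreover, $\ind B\le 2\ind U-\frac13$ in each of the following cases:
\begin{itemize}
\item[(a)] $e>1$;
\item[(b)] $\Phi$ is centerless, $U$ is a subalgebra, $\ind U>0$, and $(s-1)U_{>0}\subseteq B$ for some $s\ne1$ in $T(\kappa)$.
\end{itemize}
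\end{prop}

\begin{proof}
Give the character group of $T_\theta$ a translation invariant total order. Replace $U$ and $B$ by the spans of the highest weight components of their homogeneous elements. This preserves the indices and all the hypotheses, so we may assume that $U$ and $B$ are $T_\theta$-stable.

For a set $A\subset\Z$ which is bounded below and contains all large integers, put $c(A)=\#(\Z_{\ge0}\smallsetminus A)-\#(A\smallsetminus\Z_{\ge0})$. Then $\min A\le c(A)$, and hence $c(A+A')\le c(A)+c(A')$.

\smallskip
\emph{The case $e=1$.} Write
$$U=\bigoplus_{i\ge0}\ft_iu^i\oplus\bigoplus_{\alpha\in\Phi}\bigoplus_{i\in A_\alpha}\kappa e_\alpha u^i,\qquad \ft_i\subseteq\ft.$$
Put $c_\alpha=c(A_\alpha)$ and $c_0=\sum_i\codim\ft_i$, so that $\ind U=c_0+\sum c_\alpha$. Define $b_\alpha$ and $b_0$ for $B$ in the same way. Let $m_\alpha$ be the least $i$ with $\alpha(\ft_i)\ne0$.

Let $\Delta$ be a set of $l$ roots which are linearly independent over $\kappa$ and have independent coroots, for example a base. Then
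\begin{gather}
b_{\alpha+\beta}\le c_\alpha+c_\beta\ \ (\alpha,\beta,\alpha+\beta\in\Phi),\qquad
b_0\le\sum_{\alpha\in\Delta}(c_\alpha+c_{-\alpha}),\label{eq:roots}\\
b_\alpha\le c_\alpha+m_\alpha,\qquad \sum_{\alpha\in\Delta}m_\alpha\le c_0.\label{eq:cartan}
\end{gather}
The first three inequalities come from the brackets $[e_\alpha,e_\beta]$, $[e_\alpha,e_{-\alpha}]$ and $[\ft_{m_\alpha},e_\alpha]$. The last one is the sum over $i$ of
\begin{equation}\label{eq:level}
\#\{\alpha\in\Delta\mid m_\alpha>i\}\le\#\{\alpha\in\Delta\mid\alpha(\ft_i)=0\}\le\codim\ft_i .
\end{equation}

We average these inequalities over the Weyl group. Put $\bar c=h^{-1}\sum c_\alpha$ and $\bar b=h^{-1}\sum b_\alpha$. Each orbit of roots has $h$ times as many elements as it has simple roots. So taking $\Delta$ to be a base gives $b_0\le2\bar c$ and $\bar b\le\bar c+c_0$. If also $\bar b\le2\bar c$, then
\begin{equation}\label{eq:sum}
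\ind B=b_0+2\bar b+(h-2)\bar b\le2\bar c+2(\bar c+c_0)+2(h-2)\bar c=2\ind U .
\end{equation}
In the simply laced types, and in $\mathrm G_2$ and $\mathrm F_4$, every root is a sum of two roots of its own length. There $\bar b\le2\bar c$ follows from \eqref{eq:roots}.

In the remaining types, let the subscripts $\sh$ and $\lo$ denote averages over the short and the long roots. We have $b_\sh\le c_\sh+c_\lo$ and $b_\lo\le2c_\sh$. In type $\mathrm B_l$ with $l\ge3$ we also have $b_\lo\le2c_\lo$, so
$$\bar b=b_\sh+\tfrac12b_\lo+(l-\tfrac32)b_\lo\le 2c_\sh+2(l-1)c_\lo=2\bar c .$$
In type $\mathrm C_l$ with $l\ge2$, let $\Delta$ consist of short roots in \eqref{eq:roots} and of long roots in \eqref{eq:cartan}. This gives $b_0\le2lc_\sh$ and $lb_\lo\le lc_\lo+c_0$. Also $b_\sh\le2c_\sh$ if $l\ge3$. Hence
$$\ind B=b_0+2lb_\lo+2lb_\sh+2l(l-2)b_\sh\le2c_0+4lc_\lo+4l(l-1)c_\sh=2\ind U .$$

\smallskip
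\emph{Equality for $e=1$.} Suppose that $\Phi$ is simply laced or centerless and that $\ind B=2\ind U$. As $h>2$, \eqref{eq:sum} gives $\bar b=\bar c+c_0=2\bar c$. Also, equality holds in \eqref{eq:cartan} and \eqref{eq:level} for every root and every base $\Delta$. So the annihilator of $\ft_i$ is spanned by a subset $J$ of any given base.

If $\emptyset\ne J\ne\Delta$, choose $\alpha\in\Delta\smallsetminus J$ adjacent to a root of $J$. Then the reflected base $s_\alpha\Delta$ has fewer than $\#J$ roots in the span of $J$, which is impossible. Therefore
\begin{equation}\label{eq:allornothing}
\text{every $\ft_i$ is either $0$ or $\ft$.}
\end{equation}

Assume (b), and choose a root $\gamma$ with $\gamma(s)\ne1$. If both $\gamma$ and $-\gamma$ occur as weights of $U\cap\cL_0$, then $\ft_0$ contains the coroot of $\gamma$. Otherwise we may assume that $\gamma$ occurs only in $U_{>0}$. Then $b_\gamma\le c_\gamma$, and so $m_\gamma=0$.

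In both cases $\ft_0\ne0$, hence $\ft_0=\ft$. Thus all $m_\alpha$ vanish, $c_0=0$, and $\bar c=2\bar c$. This contradicts $\ind U>0$. The indices are integers, so case (b) follows.

\smallskip
\emph{The case $e>1$.} Here $\Phi$ is simply laced. The algebra $\cL$ is the sum of its part in $\ft[u,u^{-1}]$ and of lines $\kappa[t,t^{-1}]y$, where each $y$ is homogeneous of non-zero weight. Accordingly $U=U_\ft\oplus\bigoplus_y\bigoplus_{i\in A_y}\kappa t^iy$. Put $\tilde y=t^{c(A_y)}y$ and
$$\tilde U=\kappa[t]U_\ft\oplus\bigoplus_y\kappa[t]\tilde y .$$
Clearly $\ind\tilde U\le\ind U$.

The graded module $[\tilde U,\tilde U]$ has a $\kappa[t]$-basis of brackets $[z,\tilde y]$, where $z$ is one of the $\tilde y$ or a homogeneous element of $U_\ft$. In either case $z=t^jz'$ with $z'\in U$ and $j\ge0$. Then $B$ contains $[z',t^iy]$ for all $i\in A_y$. The span of these elements has relative codimension $-j\le0$ with respect to $\kappa[t][z,\tilde y]$. Summing over the basis gives $\ind B\le\ind[\tilde U,\tilde U]$.

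Now apply the case $e=1$ to $\kappa[u]\tilde U\subset\fg[u,u^{-1}]$. Its part in $\ft[u]$ is a direct summand and is unchanged by passing to highest weight components. Its first non-zero $\ft_i$ lies in one eigenspace of $\theta$, and $\theta$ is not scalar on $\ft$. So \eqref{eq:allornothing} fails and the inequality is strict. Dividing by $e$, we obtain $\ind[\tilde U,\tilde U]\le2\ind\tilde U-1/e$.
\end{proof}

\section{Compact open subgroups}\label{sec:local}

In this section $\G$ is any simply connected absolutely almost simple group of type $\Phi$ over a local field $\F_q(\!(t)\!)$, with $q=p^f$. We call $\G$ \emph{ramified} if it does not split over an unramified extension.

We recall some Bruhat--Tits theory (see \cite{MP}, \cite[Chapter~13]{KP} and \cite[Section~3]{SG}). A point $\xi$ of the building has a parahoric stabilizer $P$, with Moy--Prasad filtration $P_r$. The quotient $P/P_{0+}$ is $\M(\F_q)$ for a connected reductive group $\M$, and $P$ is hyperspecial if and only if $\dim\M=D$.

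The filtration of the Lie algebra gives a graded Lie algebra $\fL=\bigoplus_{r\in\R}\fL_r$ over $\F_q[t,t^{-1}]$. Here $\fL_0=\mathrm{Lie}\,\M$ and $\fL_r=P_r/P_{r+}$ for $r>0$, compatibly with commutators and with the action of $\M$. Since $p\ge5$, the algebra $\fL\otimes_{\F_q}\kappa$ is one of the graded algebras $\cL$ of Section~\ref{sec:loop}. The torus $T_\theta$ is then a maximal torus of $\M$, and $e>1$ exactly when $\G$ is ramified.

The representation $\Ad$ of $\M$ on the $D$-dimensional space $V=\bigoplus_{0\le r<1}\fL_r$ determines the action on $\fL$. Its kernel is central and \'etale, of order at most $l+1$.

There is a Haar measure $\mu$ such that, for every $\xi$,
\begin{equation}\label{eq:measure}
\mu(P_{0+})=q^{-(D+\dim\M)/2}=q^{-\ind\cL_{>0}}
\end{equation}
(see \cite[Section~2]{Pr}). The orders of finite reductive groups show that $\mu(P)\le1$, and that $\mu(P)\le q^{-1/4}$ if $P$ is not hyperspecial.

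For an open subgroup $K\le P$ put $K_+=K\cap P_{0+}$ and $\bar K=K/K_+$. The graded $\F_p$-subalgebra $W\subseteq\fL_{>0}$ associated with $K_+$ is $\bar K$-stable and has codimension $\log_p[P_{0+}:K_+]$.

\begin{lemma}\label{lem:local level}
\
\begin{itemize}
\item[(a)] An open subgroup $K\le P$ contains $P_r$ for $r>1+2\log_q[P:K]$.
\item[(b)] $[P_r,P_r]\supseteq P_{2r+1}$ for $r>0$.
\item[(c)] If $P$ is hyperspecial, then $[P,P]=P$ and every proper open subgroup has index at least $q/2$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\fg$ is perfect and $\fL$ is periodic, $\fL_r=\sum_{r'\in I}[\fL_{r'},\fL_{r-r'}]$ for every half-open interval $I$ of length $1$. This gives (b).

For (a), suppose that a non-zero $\F_p$-linear form $\phi$ on $\fL_r$ vanishes on $W_r$. Choose $r'\in(0,1]$ with $\phi([\fL_{r'},\fL_{r-r'}])\ne0$. For each integer $i$ with $0\le i<r-1$, the pairing $\phi([\cdot,\cdot])$ on $\fL_{r'+i}\times\fL_{r-r'-i}$ is the trace of a non-zero $\F_q$-bilinear form. So its rank over $\F_p$ is at least $f$. It vanishes on $W\times W$, whence
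$$\codim W_{r'+i}+\codim W_{r-r'-i}\ge f.$$
Summing over $i$ gives $2\codim W\ge(r-1)f$, and (a) follows.

In (c), the group $\M(\F_q)$ is perfect and its proper subgroups have index at least $q/2$ \cite{LSe}. Each non-zero $\fL_r$ is its adjoint module, which is irreducible by Steinberg's restriction theorem and so has no coinvariants. Hence $P$ is perfect. If $K\ne P$, then either $\bar K\ne\M(\F_q)$, or $\M(\F_q)$ acts non-trivially on some quotient $\fL_r/W_r$. In both cases $[P:K]\ge q/2$.
\end{proof}

The next proposition is the main local result.

\begin{prop}\label{prop:local}
Let $K$ be a compact open subgroup with $\mu(K)=p^{-a}$. Then $|K^\ab|\le p^b$, and $K^\ab$ has a subgroup of index at most $C$ generated by at most $b$ elements, where $b$ may be chosen as follows.
\begin{itemize}
\item[(i)] In general, $b=a+\log_pC$.
\item[(ii)] If $\G$ is ramified, $b=a-f/4$.
\item[(iii)] If $\Phi$ is centerless, $b=a-f/4$, unless $K^\ab$ is a $p$-group of order at most $p^a$.
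\end{itemize}
\end{prop}

\begin{proof}
Choose $\xi$ in a facet of maximal dimension fixed by $K$. Then $\bar K$ lies in no proper parabolic $\F_q$-subgroup of $\M$. By \cite{BT1} it has no non-trivial normal $p$-subgroup, and the same holds for $L=\Ad\bar K$.

Take $L_2\le L_1$ as in Theorem~\ref{thm:finite}(c). Passing to a normal subgroup of index at most $D!$ in $L_1$, we may assume that $L_1$ preserves each weight space of $L_2$ in $V\otimes\kappa$. The quotient $L_1/L_2$ is still perfect.

\smallskip
\emph{Linearizing $\bar K$.} For $i=1,2$ let $I_i\subseteq\mathrm{End}(V)$ be the $\F_q$-span of the elements $\gamma-1$ with $\gamma\in L_i$. It is closed under multiplication. Put
$$\mathrm S_i=\Ad\M\cap(1+I_i),\qquad \mathfrak s_i=\{X\in\fL_0\mid\ad X\in I_i\}.$$
Then $\mathfrak s_i$ is a Lie algebra, and $\mathrm S_i$ is an algebraic group containing $L_i$, of dimension at most $\dim\mathfrak s_i$. It is a linear section of a variety of degree at most $C$. By B\'ezout's theorem it has at most $C$ components and at most $Cq^{\dim\mathfrak s_i}$ rational points. Writing $w=\dim\mathfrak s_1$, we get
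\begin{equation}\label{eq:top}
|\bar K|\le Cq^w .
\end{equation}

Put $z=\dim\mathfrak s_1/[\mathfrak s_1,\mathfrak s_1]$. On each weight space of $L_2$, an element of $\mathfrak s_2$ acts as a scalar, while an element of $[\mathfrak s_1,\mathfrak s_1]$ has trace zero. As $p>D$, these two subspaces meet trivially, and so $\dim\mathfrak s_2\le z$.

The group $\mathrm S_2^\circ$ is a torus, and the image of $L_2\cap\mathrm S_2^\circ$ in $L^\ab$ has index at most $C$. Hence $|\bar K^\ab|\le Cq^z$, and $\bar K^\ab$ has a subgroup of index at most $C$ and of order prime to $p$ which is generated by $z$ elements.

Let $B\subseteq W$ be the graded subalgebra associated with $[K,K_+]$. The kernel of $K^\ab\to\bar K^\ab$ is a $p$-group of order at most $|W/B|$. So the conclusion of the proposition holds for any $b$ with
\begin{equation}\label{eq:b}
p^b\ge Cq^z|W/B| .
\end{equation}

\smallskip
\emph{Estimating $|W/B|$.} The algebra $\fL\otimes_{\F_p}\kappa$ is the direct sum of $\bar K$-stable ideals $\cL^\sigma$, indexed by the $f$ embeddings $\sigma:\F_q\to\kappa$. Order the embeddings, and let $W^\sigma$ be the projection to $\cL^\sigma$ of $(W\otimes\kappa)\cap\bigoplus_{\tau\ge\sigma}\cL^\tau$. Define $B^\sigma$ in the same way. The codimensions of the $W^\sigma$ in $\cL^\sigma_{>0}$ add up to that of $W$, and likewise for $B$.

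The space $B^\sigma$ contains $[W^\sigma,W^\sigma]$, and it contains $(\gamma-1)W^\sigma$ for all $\gamma\in\bar K$. Hence it contains $[\mathfrak s_1^\sigma,W^\sigma]$, where $\mathfrak s_1^\sigma=\mathfrak s_1\otimes_\sigma\kappa$. Thus $U=\mathfrak s_1^\sigma\oplus W^\sigma$ is a subalgebra, and $[U,U]\subseteq[\mathfrak s_1^\sigma,\mathfrak s_1^\sigma]\oplus B^\sigma$. Proposition~\ref{prop:loop} gives
$$z+\dim W^\sigma/B^\sigma\le\ind U-\delta=\ind\cL_{>0}+\codim W^\sigma-w-\delta .$$
Here $\delta=1/3$ if (a) or (b) of that proposition applies for every $\sigma$, and $\delta=0$ otherwise. Sum over $\sigma$ and use \eqref{eq:measure}:
\begin{equation}\label{eq:key}
q^z|W/B|\le\frac{q^{-w-\delta}}{\mu(K_+)}=p^a|\bar K|\,q^{-w-\delta}.
\end{equation}
Together with \eqref{eq:top} and \eqref{eq:b} this proves (i). It also proves (ii), because $Cq^{-1/3}\le q^{-1/4}$ for large $p$.

Now let $\Phi$ be centerless. If $\bar K=1$, then $w=z=0$, and by \eqref{eq:key} the group $K^\ab$ is a $p$-group of order at most $p^a$. If $\bar K\ne1$, it contains an element $s\ne1$ of order prime to $p$, which is conjugate into $T$ under $\M(\kappa)$. If moreover $w<D$, then $\ind U>0$ for every $\sigma$. So Proposition~\ref{prop:loop}(b) applies and $\delta=1/3$.

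Finally, suppose that $w=D$. Then $P$ is hyperspecial, $\mathfrak s_1=\fL_0$ and $z=0$. Each graded piece of $W^\sigma$ is an ideal of $\fg$, so $B^\sigma=W^\sigma$ and \eqref{eq:b} reads $p^b\ge C$. If $K=P$, then $K^\ab=1$. Otherwise $p^a\ge q/2$ by Lemma~\ref{lem:local level}(c), and $b=a-f/4$ satisfies \eqref{eq:b}.
\end{proof}

\section{Arithmetic subgroups}\label{sec:ar}

Let $k$ be a global function field with a place $v_0$ such that $k_{v_0}=F$. Let $\G$ be a simply connected $k$-group with $\G(k_{v_0})=H$. A coherent family $(P_v)_{v\ne v_0}$ of parahoric subgroups defines the group $\cP=\prod P_v$ and the principal arithmetic subgroup $\Lambda=\G(k)\cap\cP$. We use the measure \eqref{eq:measure} at every place, including $v_0$, and write $\mu$ also for the product measure on $\cP$. We collect the known facts that we need.

\begin{thm}\label{thm:arith}
\
\begin{itemize}
\item[(a)] {\rm(\cite{Ma,Ve,BP})} Every lattice in $H$ lies in a maximal one. Up to an automorphism of $H$, a maximal lattice is $\Gamma=N_H(\Lambda)$ for some $\Lambda$ as above. Its image in the adjoint group is $k$-rational and normalizes every $P_v$.
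\item[(b)] {\rm(\cite{Ha2}; see \cite[Section~1]{SG})} The lattice $\Gamma$ is non-uniform if and only if $\G$ is $k$-isotropic, and this is automatic outside type $\mathrm A$.
\item[(c)] {\rm(\cite{Ra,PR})} If $\G$ is $k$-isotropic, then the profinite completion of $\Lambda$ is $\cP$.
\item[(d)] {\rm(\cite[Theorem~3.7]{Pr})} If $K\le\cP$ is open, then
$$\covol(\G(k)\cap K)=q_k^{(g-1)D}/\mu(K).$$
\item[(e)] {\rm(\cite[Theorem~2]{SG})} Up to automorphisms, $H$ has at most $x^{O(\log\log x)}$ maximal lattices of covolume at most $x$.
\end{itemize}
\end{thm}

In (d), the discriminant factor of Prasad's formula for outer forms is absorbed by the normalization \eqref{eq:measure} at the ramified places. Parts (d) and (e) use the fact that the Tamagawa number of $\G$ is $1$. This is due to Gaitsgory and Lurie \cite{GL}. For split groups, which suffice for Theorem~\ref{thm1}(i), it is due to Harder \cite{Ha1}.

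Fix a maximal non-uniform lattice $\Gamma=N_H(\Lambda)$ of covolume at most $x=p^n$. Let $\Sigma_0$ be the set of places where $P_v$ is not hyperspecial, and let $\mathcal R\subseteq\Sigma_0$ be the set where $\G$ is ramified.

\begin{lemma}\label{lem:normalizer}
We have $[\Gamma:\Lambda]\le C^{1+g+f(\mathcal R)+\#\Sigma_0}$, and $\Gamma=\Lambda$ if $\Phi$ is centerless. Moreover, $\log_p[\Gamma:\Lambda]\le n+O(1)$ and
$$g\log_pq_k+f(\Sigma_0)\le Cn+O(1).$$
\end{lemma}

\begin{proof}
The coboundary map $\Gamma/\Lambda\to H^1(k,Z)$ has kernel of order at most $|Z(F)|$ \cite[Proposition~2.9]{BP}. The classes in its image are unramified outside $\Sigma_0\cup\{v_0\}$, and each local group $H^1(k_v,Z)$ has order at most $C$.

The classes which are also trivial at $\Sigma_0\cup\{v_0\}$ come from the tame fundamental group of the curve with $\mathcal R$ removed. That group is generated by at most $2g+f(\mathcal R)+1$ elements. This proves the first two assertions.

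Put $a_0=\log_p\covol(\Lambda)$. Since $q_k\le q$, Theorem~\ref{thm:arith}(d) gives
$$g\log_pq_k+f(\Sigma_0)\le4a_0+O(1).$$
For large $p$ it follows that $\log_p[\Gamma:\Lambda]\le a_0/2+O(1)$. Hence $a_0\le2n+O(1)$, and the remaining assertions follow.
\end{proof}

Enumerate the places $v\ne v_0$. For an open subgroup $K\le\cP$, let $K_v$ be the projection to $P_v$ of $K\cap\prod_{w\ge v}P_w$, and let $K^v$ be the projection of $K\cap\prod_{w\le v}P_w$. Then
$$[\cP:K]=\prod_v[P_v:K_v]=\prod_v[P_v:K^v],\qquad [K_v,K^v]\subseteq K\cap P_v .$$
Also, $K^\ab$ has a filtration whose factors are quotients of the groups $K_v^\ab$.

We filter $P_v$ using the barycenter of its facet, so that $\Gamma$ preserves the filtration. For an effective divisor $\fn=\sum n_vv$ put $\Lambda(\fn)=\G(k)\cap\prod P_{v,n_v}$. This is a normal subgroup of $\Gamma$. We need the following uniform ``level versus index'' lemma.

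\begin{lemma}\label{lem:level}
Every subgroup of $\Gamma$ of covolume at most $x$ contains some $\Lambda(\fn)$, where the support of $\fn$ contains $\Sigma_0$ and $\sum n_vf_v\le Cn+O(1)$. There are $p^{O(n)}$ such divisors, and $[\Gamma:\Lambda(\fn)]\le p^{O(n)}$ for each of them.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:arith}(c), the subgroup meets $\Lambda$ in $\G(k)\cap K$ for an open $K\le\cP$. By Lemma~\ref{lem:normalizer}, $\log_p[\cP:K]\le2n+O(1)$. Let $\Sigma$ consist of $\Sigma_0$ and the places where $K_v\ne P_v$ or $K^v\ne P_v$. Lemmas~\ref{lem:local level}(c) and~\ref{lem:normalizer} give $f(\Sigma)\le Cn+O(1)$.

For $v\notin\Sigma$ we have $K\supseteq[P_v,P_v]=P_v$. For $v\in\Sigma$, Lemma~\ref{lem:local level}(a) shows that $K_v$ and $K^v$ both contain $P_{v,r_v}$, for a positive integer
$$r_v\le2+2\log_{q_v}\bigl([P_v:K_v][P_v:K^v]\bigr).$$
By Lemma~\ref{lem:local level}(b) we can take $n_v=2r_v+1$.

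The bound on the index is immediate. The number of effective divisors of degree $j$ is at most $q_k^{j+1}$ times the class number. By Weil's bound the class number is at most $(1+\sqrt{q_k})^{2g}=p^{O(n)}$.
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}

Let $k$ be any function field with $k_{v_0}=F$, and let $\G$ be the split group over $k$. The following proposition is uniform in $k$.

\begin{prop}\label{prop:lower}
Let $S$ be a finite set of places different from $v_0$, and put $m=Df(S)$. Suppose that $m$ is large and that $f_v=O(\log m)$ for all $v\in S$. Then $H$ contains $p^{2m^2/9-O(m\log m)}$ non-uniform lattices defined over $k$, pairwise inequivalent under $\mathrm{Aut}(H)$, which satisfy
$$\log_p\covol\le\frac43m+2Dg\log_pq_k-\sum_{v\in S}\log_p|Z(k_v)| .$$
\end{prop}

\begin{proof}
Let $N_v$ be the first congruence subgroup of $\G(\cO_v)$. Its commutator subgroup is the second congruence subgroup, so $V=\bigoplus_{v\in S}N_v^\ab$ is an $m$-dimensional space over $\F_p$. For a subspace $E\le V$ of codimension $[m/3]$, with preimage $\tilde E\le\prod_SN_v$, put
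$$K_E=\tilde E\times\prod_{v\in S}Z(k_v)\times\prod_{v\notin S\cup\{v_0\}}\G(\cO_v),\qquad\Gamma_E=\G(k)\cap K_E .$$
By strong approximation, $\Gamma_E$ is dense in $K_E$. We have $\mu(N_v)=q_v^{-D}$. By Weil's bound,
$$\prod_v\mu(\G(\cO_v))^{-1}\le\zeta_k(2)^l\le2^{l(g+1)}.$$
So Theorem~\ref{thm:arith}(d) gives the stated bound on the covolume.

There are at least $p^{2m^2/9-O(m)}$ subspaces $E$. A given non-zero linear form on a summand $N_v^\ab$ vanishes on a proportion at most $p^{-2m/3}$ of them, and there are $m^{O(1)}$ such forms. Hence at least half of the subspaces project onto every summand. We keep only these.

Suppose that $\phi\in\mathrm{Aut}(H)$ maps $\Gamma_E$ onto $\Gamma_{E'}$. Then $\phi$ preserves their common commensurator, and hence its commutator subgroup $\G(k)$. By \cite{BT2}, its restriction to $\G(k)$ is composed of a $k$-automorphism of $\G$ and an automorphism of $k$. The latter fixes $v_0$, the only place where the lattices are unbounded. So $\phi$ extends to the adelic group, permutes the local factors, and maps $K_E$ onto $K_{E'}$.

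The projection of $K_E$ to $\G(k_v)$ is $Z(k_v)\times N_v$ for $v\in S$, and it is not prosolvable for $v\notin S$. Thus $\phi$ permutes the groups $N_v$ with $v\in S$. It follows that $E'$ is the image of $E$ under a linear automorphism of $V$ which permutes the summands. There are at most $(\#S)!\,p^{\sum(Df_v)^2}=p^{O(m\log m)}$ such automorphisms.
\end{proof}

Now fix $k$. Taking the places in order of degree, we can choose $S$ so that $m=\frac34n-O(\log n)$ and all the above lattices have covolume at most $x$. Since $\frac29\cdot\frac9{16}=\frac18$, this proves the lower bounds in Theorem~\ref{thm1}(i) and Theorem~\ref{thm2}. \qed

\section{Proof of the upper bound}\label{sec:upper}

We divide the proof into several steps.

\begin{step}
By Theorem~\ref{thm:arith}(e) there are $p^{o(n^2)}$ maximal lattices to consider. So it is enough to bound, uniformly in $\Gamma$, the number of subgroups of covolume at most $x$ in a maximal non-uniform lattice $\Gamma=N_H(\Lambda)$. By Lemma~\ref{lem:level} we may also fix $\fn$ and count only the subgroups which contain $\Lambda(\fn)$. The support $\Sigma$ of $\fn$ satisfies $f(\Sigma)\le Cn+O(1)$.
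\end{step}

\begin{step}
Fix $\epsilon>0$ and apply Proposition~\ref{prop:sections} to $\cG=\Gamma/\Lambda(\fn)$, whose order is $p^{O(n)}$. At the cost of a factor $p^{O(\epsilon n^2)}$, for large $n$, we may fix a lattice $A$ between $\Lambda(\fn)$ and $\Gamma$. It remains to count the subgroups of index at most $p^j$ in $M=(A/\Lambda(\fn))^\ab$, where $j\ge0$ and
$$a+j\le n+O(1),\qquad a=\log_p\covol(A).$$
Until the last step the implied constants may depend on $\epsilon$.
\end{step}

\begin{step}
Let $K$ be the closure of $A\cap\Lambda$ in $\cP$, and put $a_v=-\log_p\mu(K_v)\ge0$. By Theorem~\ref{thm:arith}(d),
\begin{equation}\label{eq:budget}
\sum_{v\in\Sigma}a_v+g\le a+\log_p[\Gamma:\Lambda]+O(1).
\end{equation}
For $v\notin\Sigma$ the group $K_v=P_v$ is perfect. For $v\in\Sigma$, Proposition~\ref{prop:local} provides a number $b_v$. We distinguish two cases.

If $\Phi$ is centerless, let $\Sigma_1$ be the set of $v\in\Sigma$ where we can take $b_v=a_v-f_v/4$, and put $\tau=0$. At the other places of $\Sigma$, the whole group $K_v^\ab$ has order at most $p^{a_v}$ and is generated by at most $a_v$ elements. There we take $b_v=a_v$.

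If $\Phi$ is not centerless, put $\Sigma_1=\mathcal R$ and $\tau=\#\Sigma$. We take $b_v=a_v-f_v/4$ on $\Sigma_1$ and $b_v=a_v+\log_pC$ elsewhere.

In both cases put
$$s=g+f(\Sigma_1),\qquad b=\sum_{v\in\Sigma}b_v .$$
Lemma~\ref{lem:normalizer} gives $[\Gamma:\Lambda]\le C^{1+s+\tau}$. So \eqref{eq:budget} yields
$$b\le a-\frac s4+\frac{C(s+\tau)}{\log p}+O(1).$$
For large $p$ we conclude that
\begin{equation}\label{eq:bj}
0\le b+j\le n-\frac s8+\frac{C\tau}{\log p}+O(1).
\end{equation}
\end{step}

\begin{step}
The image of $A\cap\Lambda$ in $M$ has index at most $[\Gamma:\Lambda]$. It is filtered by quotients of the groups $K_v^\ab$, so its order is at most $p^b$. Lift to this image the generators provided at each place, and let $M_0$ be the subgroup that they generate. Then
$$d(M_0)\le b,\qquad|M_0|\le p^b,\qquad[M:M_0]\le2^u,\quad u=C(1+s+\tau).$$

Each of $s$, $\tau$ and $b$ is at most $Cn+O(1)$. For large $p$, squaring \eqref{eq:bj} gives
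$$(b+j)^2\le n^2-\frac{sn}8+\frac{C\tau n}{\log p}+O(n).$$
By Lemma~\ref{lem:abelian}, the logarithm to base $p$ of the number of subgroups of index at most $p^j$ in $M$ is at most
$$\frac{(b+j)^2}8+\frac{u(b+u)}{\log p}+O(n)\le\frac{n^2}8-\frac{sn}{64}+\frac{C(s+\tau)n}{\log p}+O(n).$$
We choose $p_0$ so large that $C/\log p_0\le1/64$ in the last expression. The terms involving $s$ can then be dropped.
\end{step}

\begin{step}
Letting $\epsilon\to0$, we find that the number of subgroups of $\Gamma$ of covolume at most $x$ is at most
\begin{equation}\label{eq:final}
p^{\,n^2/8\,+\,C\tau n/\log p\,+\,o(n^2)},
\end{equation}
uniformly in $\Gamma$. Here $\tau$ denotes the largest value that occurs in Step~3.

If $\Phi$ is centerless, then $\tau=0$, which proves Theorem~\ref{thm1}(i). In general $\tau\le Cn+O(1)$, which gives the upper bound in Theorem~\ref{thm1}(ii).

Finally, let $k$ belong to an asymptotically bad family. Since $g=O(n)$, for every fixed $y$ we have
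$$\tau\le\#\{v\mid q_v\le y\}+\frac{f(\Sigma)}{\log_py}\le o(n)+\frac{Cn}{\log_py}.$$
Hence $\tau=o(n)$, and Theorem~\ref{thm2} follows. \qed
\end{step}

\section{The center, curves with many points and counting lattices}\label{sec:center}

It remains to prove the lower bounds in Theorem~\ref{thm1}(ii). In Proposition~\ref{prop:lower}, each place of $S$ divides the covolume by $|Z(k_v)|$ without affecting the number of lattices. This gain outweighs the cost of the genus if $k$ has enough small places.

Assume that $Z\ne1$. Let $\nu\le l+1$ be the order of $q$ modulo $|Z(\kappa)|$, and put $r=q^\nu$. Consider the tower $k_i=\F_q(y_1,\dots,y_i)$ defined by
$$y_{i+1}^r+y_{i+1}=\frac{y_i^r}{y_i^{r-1}+1}.$$
Garcia and Stichtenoth \cite{GS} proved the following.
\begin{itemize}
\item $[k_i:k_1]=r^{i-1}$, and the pole of $y_1$ is totally ramified in $k_i$.
\item The genus $g_i$ of $k_i$ is at most $r^i$.
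\item Over $\F_{r^2}$, every point $y_1=\alpha\in\F_{r^2}$ with $\alpha^r+\alpha\ne0$ splits completely.
\end{itemize}

Let $v_0$ be the pole of $y_1$ in $k_i$. It has degree one, so the completion at $v_0$ is $F$. At least $r^2/2$ of the above elements $\alpha$ generate $\F_{r^2}$ over $\F_q$. So $k_i$ has a set $S_i$ of $s_i=[r^{i+1}/(4\nu)]$ places with residue field $\F_{r^2}$. At each of them $|Z(k_v)|\ge2$. For large $p$ we have $2Dg_i\log q\le s_i/2$.

Put $m_i=Df(S_i)=2\nu Ds_i\log_pq$. For any $S\supseteq S_i$ satisfying its hypotheses, Proposition~\ref{prop:lower} produces $p^{2m^2/9-o(m^2)}$ inequivalent lattices with
\begin{equation}\label{eq:gain}
\log_p\covol\le\frac43m-\frac{s_i}{2\log p}=\frac43m-\delta m_i,\qquad\delta=\frac1{4\nu D\log q}.
\end{equation}
Taking $S=S_i$ gives
$$\limsup_{x\to\infty}\frac{\log_p\Lnu}{(\log_px)^2}\ge\frac{2/9}{(4/3-\delta)^2}\ge\frac18+\frac{3\delta}{16}.$$

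For the lower limit, note that $m_{i+1}\le2rm_i$. By Weil's bound, we can add places of degree $O(\log m_i)$ to $S_i$ so as to bring $m$ within $O(\log m_i)$ of any prescribed value in $[m_i,m_{i+1}]$. By \eqref{eq:gain} the resulting lattices satisfy
$$\log_p\covol\le\Bigl(\frac43-\frac{\delta}{2r}\Bigr)m+O(\log m).$$
Therefore
$$\liminf_{x\to\infty}\frac{\log_p\Lnu}{(\log_px)^2}\ge\frac18+\frac{3\delta}{32r}>\frac18 .$$
This completes the proof of Theorem~\ref{thm1}. \qed

\medskip

Theorem~\ref{thm2} shows that the use of curves with many points cannot be avoided in this construction. We therefore expect the exact constant in Theorem~\ref{thm1}(ii) to depend on how many small places a curve of large genus can have, and on the torsion in the class groups of such curves. Likewise, the existence of the limit seems to require nearly optimal curves at every scale of the genus. We leave both questions open.

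\begin{thebibliography}{GLNP}

\bibitem[ANS]{ANS} M. Ab\'ert, N. Nikolov, B. Szegedy, Congruence subgroup growth of arithmetic groups in positive characteristic, {\em Duke Math. J.} {\bf 117} (2003), 367--383.

\bibitem[BMS]{BMS} J. Balogh, R. Morris, W. Samotij, Independent sets in hypergraphs, {\em J. Amer. Math. Soc.} {\bf 28} (2015), 669--709.

\bibitem[BG]{BG} Y. Barnea, R. Guralnick, Subgroup growth in some pro-$p$ groups, {\em Proc. Amer. Math. Soc.} {\bf 130} (2002), 653--659.

\bibitem[BL1]{BL1} M. Belolipetsky, A. Lubotzky, Manifolds counting and class field towers, {\em Adv. Math.} {\bf 229} (2012), 3123--3146.

\bibitem[BL2]{BL2} M. Belolipetsky, A. Lubotzky, Counting non-uniform lattices, arXiv:1706.02180.

\bibitem[BLe]{BLe} G. M. Bergman, H. W. Lenstra, Jr., Subgroups close to normal subgroups, {\em J. Algebra} {\bf 127} (1989), 80--97.

\bibitem[BP]{BP} A. Borel, G. Prasad, Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups, {\em Publ. Math. IH\'ES} {\bf 69} (1989), 119--171.

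\bibitem[BT1]{BT1} A. Borel, J. Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I, {\em Invent. Math.} {\bf 12} (1971), 95--104.

\bibitem[BT2]{BT2} A. Borel, J. Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, {\em Ann. of Math.} {\bf 97} (1973), 499--571.

\bibitem[Bu]{Bu} L. M. Butler, Subgroup lattices and symmetric functions, {\em Mem. Amer. Math. Soc.} {\bf 112} (1994), no.~539.

\bibitem[CKR]{CKR} I. Capdeboscq, K. Kirkina, D. Rumynin, Subgroup growth in some profinite Chevalley groups, {\em Proc. Amer. Math. Soc.} {\bf 145} (2017), 4187--4200.

\bibitem[DS]{DS} E. Detomi, P. Shumyatsky, On the commuting probability for subgroups of a finite group, {\em Proc. Roy. Soc. Edinburgh Sect. A} {\bf 152} (2022), 1551--1564.

\bibitem[GL]{GL} D. Gaitsgory, J. Lurie, {\em Weil's conjecture for function fields}, manuscript, 2014; Volume~I, Ann. of Math. Stud. {\bf 199}, Princeton Univ. Press, 2019.

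\bibitem[GS]{GS} A. Garcia, H. Stichtenoth, On the asymptotic behaviour of some towers of function fields over finite fields, {\em J. Number Theory} {\bf 61} (1996), 248--273.

\bibitem[GLNP]{GLNP} D. Goldfeld, A. Lubotzky, N. Nikolov, L. Pyber, Counting primes, groups and manifolds, {\em Proc. Natl. Acad. Sci. USA} {\bf 101} (2004), 13428--13430.

\bibitem[H1]{Ha1} G. Harder, Chevalley groups over function fields and automorphic forms, {\em Ann. of Math.} {\bf 100} (1974), 249--306.

\bibitem[H2]{Ha2} G. Harder, \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III, {\em J. Reine Angew. Math.} {\bf 274/275} (1975), 125--138.

\bibitem[KP]{KP} T. Kaletha, G. Prasad, {\em Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[LSe]{LSe} V. Landazuri, G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, {\em J. Algebra} {\bf 32} (1974), 418--443.

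\bibitem[LP]{LP} M. Larsen, R. Pink, Finite subgroups of algebraic groups, {\em J. Amer. Math. Soc.} {\bf 24} (2011), 1105--1158.

\bibitem[Lu]{Lu} A. Lubotzky, Subgroup growth and congruence subgroups, {\em Invent. Math.} {\bf 119} (1995), 267--295.

\bibitem[LN]{LN} A. Lubotzky, N. Nikolov, Subgroup growth of lattices in semisimple Lie groups, {\em Acta Math.} {\bf 193} (2004), 105--139.

\bibitem[LS]{LS} A. Lubotzky, A. Shalev, On some $\Lambda$-analytic pro-$p$ groups, {\em Israel J. Math.} {\bf 85} (1994), 307--337.

\bibitem[Ma]{Ma} G. A. Margulis, {\em Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MP]{MP} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, {\em Invent. Math.} {\bf 116} (1994), 393--408.

\bibitem[P]{Pr} G. Prasad, Volumes of $S$-arithmetic quotients of semi-simple groups, {\em Publ. Math. IH\'ES} {\bf 69} (1989), 91--117.

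\bibitem[PR]{PR} G. Prasad, A. S. Rapinchuk, Computation of the metaplectic kernel, {\em Publ. Math. IH\'ES} {\bf 84} (1996), 91--187.

\bibitem[Ra]{Ra} M. S. Raghunathan, On the congruence subgroup problem, {\em Publ. Math. IH\'ES} {\bf 46} (1976), 107--161; II, {\em Invent. Math.} {\bf 85} (1986), 73--117.

\bibitem[RT]{RT} C. M. Roney-Dougal, G. Tracey, Subgroups of symmetric groups: enumeration and asymptotic properties, arXiv:2503.05416.

\bibitem[SG]{SG} A. Salehi Golsefidy, Counting lattices in simple Lie groups: the positive characteristic case, {\em Duke Math. J.} {\bf 161} (2012), 431--481; numbering as in arXiv:1109.6427.

\bibitem[ST]{ST} D. Saxton, A. Thomason, Hypergraph containers, {\em Invent. Math.} {\bf 201} (2015), 925--992.

\bibitem[Sh]{Sh} A. Shalev, Growth functions, $p$-adic analytic groups, and groups of finite coclass, {\em J. London Math. Soc.} {\bf 46} (1992), 111--122.

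\bibitem[V]{Ve} T. N. Venkataramana, On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic, {\em Invent. Math.} {\bf 92} (1988), 255--306.

\end{thebibliography}
\end{document}
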